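\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newenvironment{pf}{\par\noindent{\bf Proof:}}{\hfill$\square$\par\medskip}

\newcommand{\A}{\mathcal A}
\newcommand{\Hi}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\Sone}{{\mathsf S^1}}
\newcommand{\one}{\mathbf 1}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Diff}{\mathrm{Diff}_+(\Sone)}
\newcommand{\PSL}{\mathrm{PSL}(2,\R)}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\WPt}{\widetilde{\mathrm{WP}}}
\newcommand{\hn}[1]{\|#1\|_{1/2}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Implementation of circle homeomorphisms\\ in chiral conformal nets}
\author{Claude}
\date{Autonomous unpublished manuscript}
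\maketitle

\begin{abstract}
We determine which orientation preserving homeomorphisms $\phi$ of the circle
are symmetries of a non-trivial diffeomorphism covariant net. In each locally
normal representation, $\phi$ is unitarily implementable if and only if it
belongs to the Weil--Petersson group, i.e.\ $\phi$ is absolutely continuous and
$\log\phi'\in H^{1/2}$.

We construct a strongly continuous, inner implementation of this group. The
proof that no further homeomorphism can be implemented, not even locally, uses
M\"obius covariance only.
\\[1mm]
AMS Subject classification (2020): 81T40, 81T05, 81R10, 30C62
\end{abstract}

\section{Introduction}

D'Antoni, Fredenhagen and K\"oster \cite{DFK} showed that diffeomorphism
symmetry of a chiral net in its vacuum sector forces M\"obius covariance of all
its locally normal representations, with implementers in the algebra of global
observables. Here we find the largest group of orientation preserving
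homeomorphisms that can replace the M\"obius group in this statement. It is the
Weil--Petersson group, for every non-trivial net and every representation
(Theorem \ref{main}).

The result of \cite{DFK} has been strengthened several times. Weiner
\cite{We06} proved that the energy is always positive. Covariance under all
smooth diffeomorphisms is due to Carpi \cite{Ca04} for irreducible
representations and to Henriques \cite{He19} in general. Building on
\cite{CW05}, Carpi, Del Vecchio, Iovieno and Tanimoto \cite{CDIT} reached
diffeomorphisms of Sobolev class $H^s$, $s>3$, in direct sums of irreducible
representations. For the $U(1)$-current and for Virasoro nets with integral
central charge, the vacuum sector was treated for $s>2$ in \cite{DIT}, where it
is also shown that a jump in the derivative produces a proper soliton. The
Weil--Petersson group contains the $H^s$-diffeomorphisms for all $s>3/2$, and
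some of its elements are not Lipschitz continuous \cite{Sh18}.

Throughout, $\A$ is a local, M\"obius covariant net of von Neumann algebras,
indexed by the proper intervals $I\Subset\Sone$. It acts on $\Hi_0$, has
positive energy and a unique, cyclic vacuum $\Omega$, and it is {\em
non-trivial}: $\Hi_0\neq\mathbb C\Omega$. We write $\omega$ for the vacuum
state, $U_0$ for the representation of $\PSL$, $\alpha_g=\Ad U_0(g)$, and $I'$
for the interior of the complement of $I$. We use the standard consequences of
the axioms \cite{FJ,GL}: the Reeh--Schlieder property, Haag duality,
additivity, factoriality, $\bigcap_{I\ni p}\A(I)=\mathbb C\one$, and the fact
that the modular group of $(\A(I),\Omega)$ is given by a one-parameter subgroup
of $\PSL$. A {\em locally normal representation} $\pi$ is a compatible family
of normal unital representations $\pi_I$ of the $\A(I)$ on $\Hi_\pi\ne0$, and
$\pi(\A):=\bigvee_I\pi_I(\A(I))$. Hilbert spaces are separable; for $\Hi_\pi$
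this is no restriction, since our construction commutes with direct sums.

A homeomorphism, or a lift of it to $\R$, is {\em localised} in $I$ if it fixes
all points of (or over) $I'$. The net is {\em diffeomorphism covariant} if
$U_0$ extends to a continuous homomorphism from $\Diff$ to the projective
unitary group $PU(\Hi_0)$ such that every representative $V\in U_0(\phi)$
satisfies
\begin{equation}\label{cov}
V\A(I)V^*=\A(\phi I),\qquad I\Subset\Sone,
\end{equation}
and lies in $\A(I)$ when $\phi$ is localised in $I$. Unitary groups carry the
strong topology.

For a real, $2\pi$-periodic function $u$ put $\hn u^2=\sum_n|n||\hat u_n|^2$.
Let $\WPt$ be the set of increasing, locally absolutely continuous
homeomorphisms $\varphi$ of $\R$ with
$$\varphi(x+2\pi)=\varphi(x)+2\pi,\qquad \log\varphi'\in H^{1/2}.$$
We topologise it by the bijection $\varphi\mapsto(\varphi(0),\log\varphi')$
onto $\R\times H^{1/2}/\R$. The induced homeomorphisms of $\Sone$ form the {\em
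Weil--Petersson group} $\WP=\WPt/2\pi\mathbb Z$ \cite{TT,Sh18}. Both are Polish
groups in which the smooth elements are dense (Lemma \ref{group}, appendix).

For a diffeomorphism covariant net, let $\mathrm{Diff}_\A$ be the group of
pairs $(\varphi,V)$ with $\varphi\in\WPt$ smooth and $V\in U_0(\varphi)$. Our
starting point is

\begin{prop}\label{known}
Let $\A$ be diffeomorphism covariant.
\begin{enumerate}
\item {\rm(\cite{Ca04}, \cite[Section 3.2]{CKLW})} There is a central charge
$c$ and, for each smooth vector field $f$, a self-adjoint operator $T(f)$ with
$\Omega$ in its domain, such that $e^{itT(f)}\in U_0(\Exp tf)$ and
$\|T(f)\Omega\|^2=\frac c{12}\sum_{n\ge2}(n^3-n)|\hat f_n|^2$.
\item {\rm(\cite{He19}, see also \cite[Section 2.1]{Gui})} For each locally
normal $\pi$ there is a unitary representation $U_\pi$ of $\mathrm{Diff}_\A$
such that
\begin{equation}\label{loc}
U_\pi(\varphi,V)=\pi_I(V)\quad\text{whenever $\varphi$ is localised in $I$.}
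\end{equation}
\end{enumerate}
\end{prop}

Since the localised elements generate $\mathrm{Diff}_\A$, the representation
$U_\pi$ takes values in $\pi(\A)$, and \cite[Proposition 2]{DFK} gives
\begin{equation}\label{picov}
U_\pi(\varphi,V)\,\pi_I(A)\,U_\pi(\varphi,V)^*=\pi_{\varphi I}(VAV^*),
\qquad A\in\A(I).
\end{equation}

In Section \ref{sec:ext} we extend $U_0$ and $U_\pi$ by continuity. Most of the
work is in Section \ref{sec:excl}, where we start from an arbitrary isomorphism
of local algebras, with no assumption on how it acts on the stress-energy
tensor. The statements about real functions that we need are proved in the
appendix.

\section{Extending the implementation}\label{sec:ext}

In this section $\A$ is diffeomorphism covariant. The form $\|T(f)\Omega\|^2$
is a multiple of the Weil--Petersson metric \cite{NV}, and we begin by
integrating it along a path. For smooth $\varphi$ set
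$\ell(\varphi)=\min\{\|V\Omega-\Omega\|:V\in U_0(\varphi)\}$.

\begin{lemma}\label{vac}
There is a constant $C$ such that $\ell(\varphi)\le C\hn{\log\varphi'}$ for all
smooth $\varphi\in\WPt$ with $\hn{\log\varphi'}\le1$.
\end{lemma}

\begin{pf}
The function $\ell$ is continuous in the $C^\infty$ topology and
$\ell(\varphi\psi)\le\ell(\varphi)+\ell(\psi)$. By Proposition \ref{known},
$\ell(\Exp f)\le\|T(f)\Omega\|\le(c/24)^{1/2}\hn{f'}$.

Put $u=\log\varphi'$. Join $\id$ to $\varphi$ by the smooth path defined by
$\varphi_t(0)=t\varphi(0)$ and $\log\varphi_t'=tu+a_t$, where $a_t$ is a
normalising constant. Its velocity field $f_t=\dot\varphi_t\circ\varphi_t^{-1}$
satisfies $f_t'=u\circ\varphi_t^{-1}+\dot a_t$. Hence $\hn{f_t'}\le C\hn u$ by
Lemma \ref{group}(1). By continuous dependence of flows on time dependent
vector fields, $\Exp(f_{(n-1)/n}/n)\cdots\Exp(f_0/n)$ converges to $\varphi$ in
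$C^\infty$. Subadditivity and continuity of $\ell$ give the claim.
\end{pf}

The next step follows the strategy of \cite{DFK}: factorise into localised
elements and use local normality.

\begin{prop}\label{ext}
$U_0$ extends to a continuous homomorphism $\WP\to PU(\Hi_0)$. It satisfies
\eqref{cov}, and $U_0(\phi)\subset\A(I)$ if $\phi$ is localised in $I$. For
every locally normal $\pi$, $U_\pi$ extends to a strongly continuous unitary
representation of
$$\WP_\A:=\{(\varphi,V)\in\WPt\times U(\Hi_0):V\in U_0(\varphi)\}$$
with values in $\pi(\A)$, for which \eqref{loc} and \eqref{picov} hold.
\end{prop}

\begin{pf}
Polish groups are complete for the two-sided uniformity. Therefore a
homomorphism from a dense subgroup of a metrisable group into a Polish group
extends continuously as soon as it is continuous at the identity.

Let $\varphi_n\to\id$ in $\WPt$, with $\varphi_n$ smooth. By Lemma
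\ref{group}(3) we have $\varphi_n=\varphi_{n,1}\varphi_{n,2}$ for large $n$,
where $\varphi_{n,j}$ is smooth, localised in a fixed interval $I_j$, and tends
to $\id$ in $\WPt$. Lemma \ref{vac} provides
$V_{n,j}\in U_0(\varphi_{n,j})\subset\A(I_j)$ with $V_{n,j}\Omega\to\Omega$.
Since $\A(I_j)'\Omega$ is dense, $V_{n,j}\to\one$ strongly. Thus
$U_0(\varphi_n)\to1$, and $U_0$ extends to $\WPt$. The extension is trivial on
$2\pi\mathbb Z$ and descends to $\WP$.

It follows that $\mathrm{Diff}_\A$ is dense in $\WP_\A$. Suppose
$(\varphi_n,V_n)\in\mathrm{Diff}_\A$ tends to $(\id,\one)$ in $\WP_\A$. Then
$V_n=\zeta_nV_{n,1}V_{n,2}$ with phases $\zeta_n\to1$, and by normality
$$U_\pi(\varphi_n,V_n)=\zeta_n\,\pi_{I_1}(V_{n,1})\,\pi_{I_2}(V_{n,2})\to\one .$$
So $U_\pi$ extends, and its values remain in $\pi(\A)$.

Now approximate $(\varphi,V)\in\WP_\A$ by $(\varphi_n,V_n)\in\mathrm{Diff}_\A$;
then $\varphi_n\to\varphi$ uniformly. If $A\in\A(I)$ and
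$J\supset\overline{\varphi I}$, then $V_nAV_n^*$ eventually lies in $\A(J)$ and
converges strongly to $VAV^*$. By additivity and duality these $\A(J)$
intersect in $\A(\varphi I)$. This and the same argument for $\varphi^{-1}$
prove \eqref{cov}, and normality of $\pi_J$ gives \eqref{picov}. If $\varphi$
is localised in $I$, Lemma \ref{group}(2) lets us localise the $\varphi_n$ in
any given $J\supset\overline I$. This yields $V\in\A(I)$ and \eqref{loc}.
\end{pf}

\section{Excluding all other homeomorphisms}\label{sec:excl}

Up to Theorem \ref{main}, only M\"obius covariance is assumed. An isomorphism
of local algebras pulls the vacuum back to a normal state, and the correlations
in that state record how $\phi$ distorts cross ratios. We show that normality
forces these distortions to be square summable over all positions and scales.
The model for this argument is Kakutani's criterion for the equivalence of
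product measures \cite{Ka}.

We identify $\Sone$ with $\R\cup\{\infty\}$. Pairs of intervals $I=(t_1,t_2)$,
$J=(t_3,t_4)$ with disjoint closures are classified, up to $\PSL$, by
\begin{equation}\label{cr}
\chi(I,J)=\frac{t_2-t_1}{t_3-t_1}\cdot\frac{t_4-t_3}{t_4-t_2}\in(0,1).
\end{equation}
If $J$ contains $\infty$, so that $t_4<t_1<t_2<t_3$, this reads
\begin{equation}\label{cr2}
\chi(I,J)=s+s'-ss',\qquad s=\frac{t_2-t_1}{t_3-t_1},\quad
s'=\frac{t_2-t_1}{t_2-t_4}.
\end{equation}
For a state $\nu$ and self-adjoint $A,B$ let
$\Cov_\nu(A,B)=\mathrm{Re}\,\nu(AB)-\nu(A)\nu(B)$ and
$\sigma_\nu(A)=\Cov_\nu(A,A)^{1/2}$. Define a function $D$ on $(0,1)$ by
$$D(\chi(I,J))=\sup\{\Cov_\omega(A,B):A\in\A(I),\ B\in\A(J)
\text{ self-adjoint contractions}\}.$$
Let $\Sigma$ be the set of points of $(0,1/16)$ at which $D$ has a strictly
positive derivative.

\begin{lemma}\label{D}
$D$ is non-decreasing and locally Lipschitz, and $0<D(\chi)\le2\chi$. The set
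$\Sigma$ accumulates at $0$.
\end{lemma}

\begin{pf}
Monotonicity follows from isotony. If $D(\chi(I,J))=0$, the Reeh--Schlieder
property gives $\A(I)\Omega=\mathbb C\Omega$, which is excluded. The conformal
cluster theorem of Fredenhagen and J\"or\ss\ \cite{FJ} states that
$|\omega(AB)|\le\chi(I,J)\|A\|\|B\|$ for $A\in\A(I)$, $B\in\A(J)$ with
$\omega(A)=0$. This gives the upper bound.

For $t>1$, $D(t^{-2})$ is the supremum of the functions
$\langle(A-\omega(A))\Omega,e^{itP}B\Omega\rangle$, where $P\geq0$ generates
translations and $A,B\in\A((0,1))$ are self-adjoint contractions. Each function
is holomorphic and bounded by $1$ in the upper half-plane, and real for $t>1$.
By Schwarz reflection and Cauchy's estimate its derivative at $t>1$ is at most
$1/(t-1)$ in modulus. So $D$ is locally Lipschitz. As $D>0$ and $D(0+)=0$, $D'$
cannot vanish almost everywhere on any interval $(0,\epsilon)$.
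\end{pf}

For the next three lemmas, $\phi$ is an increasing homeomorphism of $\R$,
$O\ni0$ is a bounded open interval, and $\theta:\A(O)\to\A(\phi O)$ is a
$*$-isomorphism with
\begin{equation}\label{theta}
\theta(\A(I))=\A(\phi I),\qquad I\subset O.
\end{equation}
The state $\nu=\omega\circ\theta$ is normal. For $I,J\subset O$, and with $A,B$
as in the definition of $D$,
\begin{equation}\label{Dnu}
\sup_{A,B}\Cov_\nu(A,B)=D(\chi(\phi I,\phi J)).
\end{equation}
For $K\subset O$ let $\delta(K)$ be the norm of $\nu-\omega$ on $\A(K)$. On
$\A(K)$ the state $\nu$ is given by a unit vector $\Psi_K$ in the natural cone,
and $\|\Psi_K-\Omega\|^2\le\delta(K)$ \cite[Theorem 2.5.31]{BR}.

Positions and scales are labelled by points $z=x_z+iy_z$ of the upper
half-plane. Its hyperbolic distance $d$ is invariant under the maps
$g_z(t)=x_z+y_zt$, and
\begin{equation}\label{hyp}
2\cosh d(i,x+iy)=(1+x^2+y^2)/y .
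\end{equation}
Let $\phi_z$ be $\phi\circ g_z$ followed by the affine map which makes
$\phi_z(\pm1)=\pm1$. We measure the non-linearity of $\phi$ on $K_z=g_z[-1,1]$
by
$$b(z)=\max_{|t|\le1}|\phi_z(t)-t| .$$

\begin{lemma}\label{flat}
Let $p\in O$. Then $\delta(K)\to0$ as $K$ shrinks to $p$, and $\phi_z\to\id$
locally uniformly as $z\to p$.
\end{lemma}

\begin{pf}
The first assertion is an argument of Roberts \cite{Ro}: weak cluster points of
contractions localised in intervals shrinking to $p$ are scalars, and on these
the normal states $\nu$ and $\omega$ agree.

Let $z_n\to p$ and $\phi_n=\phi_{z_n}$. On contractions in $\A(K)$ the forms
$\Cov_\nu$ and $\Cov_\omega$ differ by at most $3\delta(K)$. So by \eqref{Dnu},
for bounded $I<J$ with disjoint closures,
\begin{equation}\label{lim}
D(\chi(\phi_nI,\phi_nJ))\to D(\chi(I,J))>0 .
\end{equation}
By Lemma \ref{D}, $\chi(\phi_nI,\phi_nJ)$ stays away from $0$, and hence so do
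both of its factors in \eqref{cr}. This means that
$\liminf|\phi_nI|/|\phi_nK|>0$ for bounded intervals $I\subset K$ with a common
endpoint, and therefore for all bounded $I\subset K$. As
$\phi_n(\pm1)=\pm1$, Helly's selection theorem shows that each subsequence has
a further subsequence converging pointwise to a finite, strictly increasing
function $\psi$. It suffices to prove $\psi=\id$, since pointwise convergence
of monotone functions to $\id$ is locally uniform.

Put $\tilde\psi=\psi$ if $\psi(+\infty)=\infty$, and
$\tilde\psi=1/(\psi(+\infty)-\psi)$ otherwise. Both functions give the same
cross ratios. Passing to the limit in \eqref{lim} and then letting
$t_4\to\infty$, we obtain
$$D\Big(\frac{\tilde\psi(t_2)-\tilde\psi(t_1)}{\tilde\psi(t_3)-\tilde\psi(t_1)}\Big)
=D\Big(\frac{t_2-t_1}{t_3-t_1}\Big),\qquad t_1<t_2<t_3 .$$
Fix $\chi\in\Sigma$. The value $D(\chi)$ is taken only once, so $\tilde\psi$
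preserves the division of intervals in the ratio $\chi:(1-\chi)$. Repeated
division of an interval produces a dense subset, on which $\tilde\psi$ is
affine. By monotonicity $\tilde\psi$ is affine. It cannot then be positive
everywhere, so $\tilde\psi=\psi=\id$.
\end{pf}

We now shrink $O$ around $0$ so that $\delta(O)\le1$, and $b(z)\le1/100$
whenever $K_z\subset\overline O$. Then the images of the three thirds of an
interval $K\subset O$ have lengths within a factor $2$ of each other. Moreover
$|\phi I|\le0.51|\phi K|\le2^{-7/8}|\phi K|$ if $I\subset K$ has half the
length of $K$. By iteration,
\begin{equation}\label{hoelder}
|\phi I|/|\phi K|\le2\,(|I|/|K|)^{7/8},\qquad I\subset K\subset O .
\end{equation}
With \eqref{cr} and \eqref{cr2} this gives, whenever all four endpoints lie in
$O$,
\begin{equation}\label{crh}
\chi(\phi I,\phi J)\le4\,\chi(I,J)^{3/4}.
\end{equation}
Next, $|\langle\Psi_O,\Omega\rangle|\ge1/2$, and for self-adjoint $Y\in\A(O)$
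$$(\nu(Y)-\omega(Y))\langle\Psi_O,\Omega\rangle
=\langle\Psi_O,(Y-\omega(Y))\Omega\rangle-\langle(Y-\nu(Y))\Psi_O,\Omega\rangle .$$
Thus fluctuations control the difference of expectation values:
\begin{equation}\label{mean}
|\nu(Y)-\omega(Y)|\le2\,(\sigma_\nu(Y)+\sigma_\omega(Y)).
\end{equation}

We apply this first to observables in disjoint intervals. For a bounded
interval $I$, the concentric interval of $m$ times its length is written $mI$.

\begin{lemma}\label{mu}
There is a bounded non-decreasing function $M$ on $\overline O$ such that
$\mu((s,t)):=M(t)-M(s)$ satisfies $\delta(I)^2\le\mu(3I)$ whenever
$3I\subset O$.
\end{lemma}

\begin{pf}
Take finitely many $I_k$ such that the $3I_k\subset O$ are pairwise disjoint.
Choose self-adjoint contractions $A_k\in\A(I_k)$ with
$(\nu-\omega)(A_k)=\delta(I_k)$. For bounded intervals
$\chi(I,J)\le-\log(1-\chi(I,J))=\int_I\int_J(t-s)^{-2}\,dt\,ds$. Hence
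$$\sum_{l\ne k}\chi(\phi I_k,\phi I_l)\le
\int_{\phi I_k}\int_{\R\setminus\phi(3I_k)}\frac{dt\,ds}{(t-s)^2}\le4 ,$$
because $|t-s|\ge|\phi I_k|/2$ in this integral. By \eqref{Dnu} and Lemma
\ref{D}, the symmetric matrix $\Cov_\nu(A_k,A_l)$ has absolute row sums at most
$9$. The same holds for $\omega$. For $Y=\sum\delta(I_k)A_k$, inequality
\eqref{mean} now yields $\sum\delta(I_k)^2\le12(\sum\delta(I_k)^2)^{1/2}$, so
the sum is at most $144$. Let $M(t)$ be its supremum over all such families
with $3I_k\subset O\cap(-\infty,t)$. If $3I=(s,t)$, adding $I$ to a family shows
$M(t)\ge M(s)+\delta(I)^2$.
\end{pf}

The central estimate also covers nested intervals. Write $E^\rho$ for the open
$\rho$-neighbourhood of $E\subset\R$, and fix the following data:
\begin{itemize}
\item bounded intervals $I,J$ with disjoint closures, and $E=I\cup J$;
\item numbers $0<\rho<1\le R$ with $E^{3\rho}\subset H:=(-R,R)$;
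\item a function $0\le k\in C_c^\infty(\PSL)$ of Haar integral $1$, such that
$hI\subset I^\rho$ and $hJ\subset J^\rho$ for $h\in\supp k$.
\end{itemize}
We call $z$ {\em light} for $(I,J)$ if
$$g_z(7H)\subset O\quad\text{and}\quad
\max\{\mu(g_zI^{3\rho}),\mu(g_zJ^{3\rho})\}\le\tfrac12\,\mu(g_z(3H)).$$
A set is {\em $L$-separated} if its points have mutual hyperbolic distance at
least $L$.

\begin{lemma}\label{square}
There are constants $L,C$ with the following property. Let
$X\in\A(I)\vee\A(J)$ be a self-adjoint contraction with $\omega(X)=0$, and put
$X_z=\int k(h)\,\alpha_{g_zh}(X)\,dh$. Then every finite $L$-separated set $Z$
of light points satisfies
$$\sum_{z\in Z}\nu(X_z)^2\le C .$$
\end{lemma}

\begin{pf}
All constants below are independent of $X$ and $Z$. Choose $L\ge1$ so large
that the sets $g_z\supp k$, $z\in Z$, are disjoint and that, for distinct
$z,w\in Z$,
\begin{equation}\label{sep}
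y_w\le y_z\ \text{ and }\ |x_w-x_z|\le6Ry_z\quad\Longrightarrow\quad
6Ry_w<\rho y_z .
\end{equation}
For real $f\in\ell^2(Z)$ put $Y_f=\sum f_zX_z$. Let $S<\infty$ be the least
constant with $\sigma_\nu(Y_f)\le S\|f\|$ for all $f$. We shall prove
$S^2\le C(1+S)$.

\smallskip\noindent{\em Step 1: vacuum fluctuations.}
On $\Omega^\perp$, $U_0$ is a direct sum of irreducible representations of
lowest weights $n\ge1$. These are square integrable, with formal degree
proportional to $2n-1$ \cite{Ba}. By the orthogonality relations,
$\|\int F(g)U_0(g)\xi\,dg\|\le C\|F\|_2\|\xi\|$ for $\xi\perp\Omega$ and
$F\in C_c(\PSL)$. Take $\xi=X\Omega$ and $F=\sum f_z\,k(g_z^{-1}\,\cdot\,)$.
Together with \eqref{mean} this gives
\begin{equation}\label{apriori}
\|Y_f\Omega\|\le C\|f\|,\qquad |\nu(Y_f)|\le\nu(Y_f^2)^{1/2}\le C(1+S)\|f\| .
\end{equation}

\smallskip\noindent{\em Step 2: nested points.}
For $z,w\in Z$ write $w\prec z$ if $w\ne z$, $y_w\le y_z$ and
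$x_w\in g_zE^{2\rho}$. In that case \eqref{sep} shows that $y_w<y_z$ and
$g_wH\subset g_zH$. Put
$$\delta_z=\delta(g_zH)\le1,\qquad\lambda_z=1+\tfrac12\log(1/\delta_z)\in[1,\infty].$$
Fix $w$ and list the points $z_1,z_2,\dots$ with $w\prec z_j$ in order of
decreasing imaginary part. All intervals $g_{z_j}H$ contain $x_w$. By
\eqref{sep}, $g_{z_{j+1}}(3H)$ therefore has length less than $\rho y_{z_j}$.
Since it contains $x_w$, it lies in $g_{z_j}I^{3\rho}$ or in
$g_{z_j}J^{3\rho}$. Lightness gives
$\mu(g_{z_{j+1}}(3H))\le\frac12\mu(g_{z_j}(3H))$. By Lemma \ref{mu},
$\delta_{z_j}^2\le2^{1-j}\mu(O)$, so $\lambda_{z_j}\ge j/C$ and
\begin{equation}\label{chain}
\sum_{z:\,w\prec z}\lambda_z^{-2}\le C\qquad\text{for every }w\in Z .
\end{equation}

\smallskip\noindent{\em Step 3: unrelated pairs.}
If neither $w\prec z$ nor $z\prec w$, we claim that
\begin{equation}\label{decay}
|\Cov_\nu(X_z,X_w)|+|\Cov_\omega(X_z,X_w)|\le Ce^{-\frac34d(z,w)} .
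\end{equation}
We may assume $w\ne z$ and $g_z^{-1}w=x+iy$ with $y\le1$. Then
$X_w\in\A(g_zH_1)$, where $H_1=(x-Ry,x+Ry)$. If $|x|>6R$, put $H_2=H$; then
$\chi(H_1,H_2)\le Cy/x^2$. If $|x|\le6R$, we have $6Ry<\rho$ and
$x\notin E^{2\rho}$. In this case put $H_2=(x-\rho,x+\rho)'$; then
$\chi(H_1,H_2)\le Cy$ by \eqref{cr2}. In both cases $E^\rho\subset H_2$, and
$\chi(H_1,H_2)\le Ce^{-d(z,w)}$ by \eqref{hyp}. Since
$X_z\in\A(g_zI^\rho)\vee\A(g_zJ^\rho)$, we have $X_z\in\A(g_zH_2)$ and
$\theta(X_z)\in\A(\phi g_zH_2)$. The endpoints of $g_zH_1$ and $g_zH_2$ lie in
$O$, so Lemma \ref{D} and \eqref{crh} prove \eqref{decay}.

The kernel $e^{-\frac34d}$ defines a bounded operator on $\ell^2(Z)$ by Schur's
test. Indeed, comparing the sum with an integral over disjoint hyperbolic discs
of radius $1/2$,
$$\sum_we^{-\frac34d(z,w)}y_w^{1/2}\le Cy_z^{1/2}
\iint\Big(\frac y{1+x^2+y^2}\Big)^{3/4}y^{1/2}\,\frac{dx\,dy}{y^2}
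\le Cy_z^{1/2}.$$

\smallskip\noindent{\em Step 4: related pairs.}
Fix $z$, let $f^z$ be the restriction of $f$ to $\{w:w\prec z\}$, and put
$Y=Y_{f^z}$. We claim that
\begin{equation}\label{rel}
|\Cov_\nu(X_z,Y)-\Cov_\omega(X_z,Y)|\le C(1+S)\,\lambda_z^{-1}\|f^z\| .
\end{equation}
Both operators lie in $\mathcal M=\A(g_zH)$, so we may assume $\delta_z>0$.
Write $\lambda=\lambda_z$.

We first approximate $X_z\Omega$ from the commutant of $\mathcal M$. Let
$\tau_t$ and $\mathcal J$ be the modular group and conjugation of
$(\mathcal M,\Omega)$. We have $\tau_t=\alpha_{g_zh_tg_z^{-1}}$ for a
one-parameter group $h_t$ depending only on $H$. As $k$ is smooth,
$\|\tau_t(X_z)-X_z\|\le C|t|$. Fix a real Schwartz function $q$ of integral $1$
whose Fourier transform is supported in $[-1,1]$. It is entire, with
$|q(t+is)|\le Ce^{|s|}(1+t^2)^{-1}$. The self-adjoint operator
$\hat X=\int\lambda q(\lambda t)\tau_t(X_z)\,dt$ is entire for $\tau$, and
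$X'=\mathcal J\tau_{-i/2}(\hat X)\mathcal J\in\mathcal M'$ satisfies
$X'\Omega=\hat X\Omega$. Consequently
$$\|X'\|\le Ce^{\lambda/2},\qquad\|(X_z-X')\Omega\|\le C/\lambda .$$
Put $\Psi=\Psi_{g_zH}$ and $\eta=\Psi-\Omega$, so that
$\|\eta\|\le\delta_z^{1/2}=e^{1-\lambda}$. Since $X'$ commutes with $Y$,
$$\nu(X_zY)-\omega(X_zY)=\langle\eta,X_zY\Psi\rangle+\langle X'Y\Omega,\eta\rangle
+\langle(X_z-X')\Omega,\,Y\Psi-Y\Omega\rangle .$$
Each term is at most $C\lambda^{-1}(\|Y\Psi\|+\|Y\Omega\|)$ in modulus. So is
$\nu(X_z)\nu(Y)$, because $\omega(X_z)=0$ and hence $|\nu(X_z)|\le\delta_z$.
Now \eqref{rel} follows from \eqref{apriori}.

\smallskip\noindent{\em Step 5: conclusion.}
Expand $\sigma_\nu(Y_f)^2-\sigma_\omega(Y_f)^2$ as a sum over pairs. By Steps 1,
3 and 4,
$$\sigma_\nu(Y_f)^2\le C\|f\|^2+C(1+S)\sum_z|f_z|\,\lambda_z^{-1}\|f^z\| .$$
The last sum is at most $C\|f\|^2$ by the Cauchy--Schwarz inequality, since
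\eqref{chain} gives
$$\sum_z\lambda_z^{-2}\|f^z\|^2=\sum_wf_w^2\sum_{z:\,w\prec z}\lambda_z^{-2}
\le C\|f\|^2 .$$
Hence $S^2\le C(1+S)$, and $S$ is bounded independently of $X$ and $Z$. The
lemma follows from \eqref{apriori} with $f_z=\nu(X_z)$.
\end{pf}

We now convert this estimate into regularity of $\phi$. For a continuous
function $v$ let $v[s,t]=(v(t)-v(s))/(t-s)$. The first variation of
$\log\chi(I,J)$ under the map $\id+\epsilon v$ is
$$\beta_v(I,J)=v[t_1,t_2]+v[t_3,t_4]-v[t_1,t_3]-v[t_2,t_4].$$
We give $C(\R)$ the topology of locally uniform convergence, and put
$Q_r=\{x+iy:|x|<r,\ 0<y<r\}$.

\begin{prop}\label{nec}
Let $\phi$ be an orientation preserving homeomorphism of $\Sone$. Suppose that
each point lies in an interval $O$ for which there is a $*$-isomorphism
$\theta:\A(O)\to\A(\phi O)$ satisfying \eqref{theta}. Then $\phi\in\WP$.
\end{prop}

\begin{pf}
Fix a point. After composing with rotations we may assume that it is $0$ and
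that $\phi(\infty)=\infty$. Shrink $O$ as above and let $[-2r,2r]\subset O$. By
Lemma \ref{crit} it suffices to prove $\int_{Q_r}b^2\,y^{-2}dx\,dy<\infty$.
Lemma \ref{select} reduces this to
$$\sum_{z\in Z}b(z)^2<\infty$$
for a certain $1$-separated set $Z\subset Q_{2r}$, on which the functions
$v_z=(\phi_z-\id)/b(z)$ form a relatively compact family. We may assume $Z$
infinite. Along an enumeration of $Z$ we have $y_z\to0$, and hence $b(z)\to0$
by Lemma \ref{flat}. The cluster points of $(v_z)$ form a compact set, and any
neighbourhood of this set contains $v_z$ for all but finitely many $z$. So it
is enough to find, for each cluster point $v$, a neighbourhood $\mathcal O$ with
$\sum_{z:\,v_z\in\mathcal O}b(z)^2<\infty$.

By Lemmas \ref{select} and \ref{test} and compactness, there are finitely many
pairs $I_j<J_j$ with $|I_j|=|J_j|$ such that
$$\chi_j:=\chi(I_j,J_j)\in\Sigma,\qquad\beta_v(I_j,J_j)<0,\qquad
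\bigcap_j(\overline{I_j}\cup\overline{J_j})=\emptyset .$$
As $\chi_j<1/16$, the intervals $3I_j$ and $3J_j$ have disjoint closures.
Choose $\rho<1$ so small that this remains true for $3(I_j^\rho)$ and
$3(J_j^\rho)$, and that $\bigcap_j(I_j^{3\rho}\cup J_j^{3\rho})=\emptyset$.
Choose $R\ge1$ so that $H=(-R,R)$ contains all these intervals. By continuity
we can choose $\mathcal O$, and $k$ as required for Lemma \ref{square}, so that
$\beta_u(hI_j,hJ_j)$ is bounded above by a negative constant for
$u\in\mathcal O$, $h\in\supp k$ and all $j$. Uniformly in $z\in Z$ with $b(z)$
small and in $h\in\supp k$,
$$\log\chi(\phi g_zhI_j,\phi g_zhJ_j)
=\log\chi_j+b(z)\,\beta_{v_z}(hI_j,hJ_j)+O(b(z)^2).$$
Since $D'(\chi_j)>0$, there is $\gamma>0$ such that, for all but finitely many
$z\in Z$ with $v_z\in\mathcal O$, we have $g_z(7H)\subset O$ and
\begin{equation}\label{drop}
D(\chi(\phi g_zhI_j,\phi g_zhJ_j))\le D(\chi_j)-\gamma\,b(z)
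\qquad\text{for all $j$ and $h\in\supp k$.}
\end{equation}

Each of these $z$ is light for some pair $(I_j,J_j)$. Otherwise we could select,
for every $j$, one of $g_zI_j^{3\rho}$, $g_zJ_j^{3\rho}$ on which $\mu$ exceeds
$\frac12\mu(g_z(3H))$. No two selected intervals can be disjoint. Being
intervals, they would then have a common point, contrary to the choice of
$\rho$. Furthermore, a $1$-separated set is a finite union of $L$-separated
sets for any $L$, because a disc of radius $L$ contains a bounded number of its
points. It therefore remains to bound $\sum_{Z_0}b(z)^2$ uniformly over finite
$L$-separated sets $Z_0$ of points which satisfy \eqref{drop} and are light for
one pair $(I,J)=(I_j,J_j)$. Here $L$ may be taken as large as we like.

Given $\epsilon>0$, pick self-adjoint contractions $A\in\A(I)$, $B\in\A(J)$
with $\Cov_\omega(A,B)\ge D(\chi_j)-\epsilon$. Put $A_0=A-\omega(A)$,
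$B_0=B-\omega(B)$ and $X=\frac15(A_0B_0-\omega(A_0B_0))$. For $g=g_zh$,
\eqref{Dnu} gives
$$D(\chi(\phi gI,\phi gJ))\ge\Cov_\nu(\alpha_gA,\alpha_gB)
=\Cov_\omega(A,B)+5\nu(\alpha_gX)-\nu(\alpha_gA_0)\,\nu(\alpha_gB_0).$$
We combine this with \eqref{drop} and integrate against $k$:
\begin{equation}\label{final}
\gamma\,b(z)\le\epsilon+5|\nu(X_z)|+\delta(g_zI^\rho)\,\delta(g_zJ^\rho),
\qquad z\in Z_0 .
\end{equation}
The second term is bounded in $\ell^2(Z_0)$ by Lemma \ref{square}. For the
third, consider the rectangles $3(g_zI^\rho)\times3(g_zJ^\rho)\subset O\times O$.
A point $(s,t)$ of such a rectangle has $|t-s|$ comparable to $y_z$ and
$|s-x_z|\le Ry_z$, so it determines $z$ up to bounded hyperbolic distance. For
large $L$ the rectangles are thus pairwise disjoint. They stay disjoint if each
side $(s,s')$ is replaced by $(M(s),M(s'))$. Comparing areas and using Lemma
\ref{mu}, we get
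$$\sum_{z\in Z_0}\delta(g_zI^\rho)^2\,\delta(g_zJ^\rho)^2\le\mu(O)^2 .$$
Both bounds are independent of $\epsilon$ and $Z_0$. Letting $\epsilon\to0$ in
\eqref{final} completes the proof.
\end{pf}

The two sections combine to give the main result.

\begin{theo}\label{main}
Let $\A$ be a non-trivial diffeomorphism covariant net and $\pi$ any locally
normal representation of $\A$.
\begin{enumerate}
\item An orientation preserving homeomorphism $\phi$ of $\Sone$ admits a
unitary $V$ on $\Hi_\pi$ with
$$V\pi_I(\A(I))V^*=\pi_{\phi I}(\A(\phi I))\quad\text{for all }I\Subset\Sone$$
if and only if $\phi$ is absolutely continuous and $\log\phi'\in H^{1/2}$. The
``only if'' part holds for every non-trivial M\"obius covariant net.
\item There is a unique strongly continuous unitary representation $U_\pi$ of
$\WP_\A$ with values in $\pi(\A)$ which satisfies \eqref{picov} and
$U_\pi(\id,\zeta\one)=\zeta\one$ for all phases $\zeta$. It also satisfies
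\eqref{loc}.
\item $U_0$ is an isomorphism of topological groups from $\WP$ onto the closure
of $U_0(\Diff)$ in $PU(\Hi_0)$.
\end{enumerate}
\end{theo}

\begin{pf}
The existence statements in (1) and (2) are Proposition \ref{ext}. Conversely,
let $V$ be as in (1). The $\pi_I$ are injective because the $\A(I)$ are
factors, so Proposition \ref{nec} applies to
$\theta=\pi_{\phi O}^{-1}\circ\Ad V\circ\pi_O$.

Two representations as in (2) differ by a continuous homomorphism from $\WPt$
into the unitary group of the centre of $\pi(\A)$. The smooth elements of
$\WPt$ form a perfect group: $\Diff$ is simple, and $2\pi\mathbb Z$ lies in the
universal cover of $\PSL$, which is perfect. As this subgroup is dense, the
homomorphism is trivial.

For (3), let $\Gamma\subset\mathrm{Homeo}_+(\Sone)\times PU(\Hi_0)$ be the
group of all pairs satisfying \eqref{cov}. It is closed, by the limit argument
in the proof of Proposition \ref{ext}, and hence Polish. By (1) the first
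projection maps $\Gamma$ into $\WP$. This homomorphism of Polish groups has a
closed graph, so it is continuous \cite[9.10, 14.12]{Ke}. Thus, to see that
$U_0$ is an embedding, we only have to show that $U_0(\phi_n)\to1$ implies
$\phi_n\to\id$ uniformly.

If this fails, suitable lifts of a subsequence converge pointwise to a
non-decreasing $\psi$ for which the periodic function $\psi-\id$ is not a
constant in $2\pi\mathbb Z$. There is then a continuity point $p$ with
$\psi(p)-p\notin2\pi\mathbb Z$, since otherwise $\psi-\id$ would be
non-decreasing on the set of continuity points and hence constant. For a small
interval $I$ around $p$ we have $\phi_nI\subset I'$ far out in the subsequence.
In the limit $\A(I)\subset\A(I')$, which is impossible for a non-trivial net.
So $U_0$ is an embedding. Its image is a Polish subgroup, hence closed, and
$U_0(\Diff)$ is dense in it.
\end{pf}

Restricted to the M\"obius group, (2) is the theorem of \cite{DFK}. Restricted
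to Sobolev diffeomorphisms, it lowers the threshold of \cite{CDIT} from $s>3$ to
$s>3/2$ and removes the hypothesis that $\pi$ is a direct sum of irreducibles.
By (1) the group cannot be enlarged, and by (3) its topology cannot be weakened.

For the $U(1)$-current the answer is suggested by known results.
Quasisymmetric maps act symplectically on $H^{1/2}/\R$ \cite{NS}, and the
antilinear part of this action is Hilbert--Schmidt exactly on $\WP$
\cite{TT,HS}. Shale's criterion \cite{Sha} therefore singles out $\WP$ for this
particular action by Bogoliubov transformations. The Weil--Petersson class has
also been advocated as the natural regularity for sewing in conformal field
theory \cite{RSS}. Theorem \ref{main} needs no Fock space and places no
condition on the form of the action. The latter matters because a unitary in
(1) need not preserve the stress-energy tensor: for the $U(1)$-current, every
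Weyl operator implements $\phi=\id$.

\section*{Appendix}

The first lemma is used in Section \ref{sec:ext}. Its parts (1) and (2) are
essentially known \cite{NS,TT,Sh18}, and (3) is a Weil--Petersson version of
the localisation lemma of \cite{DFK}.

\begin{lemma}\label{group}
\begin{enumerate}
\item If $\varphi\in\WPt$ and $\hn{\log\varphi'}\le r$, then
$\hn{u\circ\varphi^{\pm1}}\le C(r)\hn u$ for all $u\in H^{1/2}$.
\item $\WPt$ is a Polish group, convergence in it implies uniform convergence,
and its smooth elements are dense. An element localised in $I$ is a limit of
smooth elements localised in any given $J\supset\overline I$.
\item Let $\overline J\subset I\Subset\Sone$. On a neighbourhood of $\id$ there
is a continuous map $\Xi$ into $\WPt$ which preserves smoothness and fixes
$\id$, such that $\Xi(\varphi)$ is localised in $I$ and
$\Xi(\varphi)^{-1}\varphi$ is localised in $J'$.
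\end{enumerate}
\end{lemma}

\begin{pf}
(1) The Lebedev--Milin inequality \cite[Section 5.1]{Du} states that
\begin{equation}\label{LM}
\frac1{2\pi}\int_0^{2\pi}e^{u-\hat u_0}\le\exp\big(\tfrac12\hn u^2\big).
\end{equation}
The seminorm is M\"obius invariant. So the product of the Poisson integrals of
$\varphi'$ and $1/\varphi'$ is at most $e^{r^2}$ throughout the disc, and
$\int_K\varphi'\int_K1/\varphi'\le Ce^{r^2}|K|^2$ for all arcs $K$. If $I$ is
one half of $K$, the inequality $|I|^2\le\int_I\varphi'\int_K1/\varphi'$ gives
$|\varphi K|\le4Ce^{r^2}|\varphi I|$. Thus $\varphi$ is quasisymmetric, and it
has a quasiconformal extension to the disc with dilatation bounded in terms of
$r$ \cite{BA}. Quasi-invariance of the Dirichlet integral proves (1).

(2) By \eqref{LM}, if $u_n\to u$ in $H^{1/2}$ then $e^{\pm u_n}$ is bounded in
$L^4$, and so converges to $e^{\pm u}$ in $L^2$. Let $\varphi_n\to\varphi$. The
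means of $\log\varphi_n'$ are fixed by $\int_0^{2\pi}\varphi_n'=2\pi$, so they
converge too. It follows that $\varphi_n^{\pm1}\to\varphi^{\pm1}$ uniformly,
with derivatives bounded in $L^2$. For smooth $u$, the functions
$u\circ\varphi_n^{\pm1}$ converge uniformly and are bounded in $H^1$, hence
converge in $H^{1/2}$. By (1) and density,
$(u,\varphi)\mapsto u\circ\varphi^{\pm1}$ is jointly continuous. The group
operations are therefore continuous, in view of
$$\log(\varphi\psi)'=(\log\varphi')\circ\psi+\log\psi',\qquad
\log(\varphi^{-1})'=-(\log\varphi')\circ\varphi^{-1}.$$
Density follows by mollifying $u=\log\varphi'$. If $\varphi$ is localised in
$I$, take mollifications $u_n$ supported close to $I$ and a bump function
$\kappa$ supported in $J\setminus\overline I$. Put
$\varphi_n'=e^{u_n}+a_n\kappa$, with $a_n\to0$ chosen to make the integral over
a period $2\pi$, and take $\varphi_n=\id$ over $J'$.

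(3) Lift the intervals to $J=(x_1,x_2)\subset I=(x_0,x_3)$. Take a smooth
function $\kappa_0$ supported in $I$ and equal to $1$ on $J$. Take bump
functions $\kappa_1,\kappa_2$ of integral $1$, supported in $(x_0,x_1)$ and
$(x_2,x_3)$ respectively, away from $\supp\kappa_0$. Extend all three
periodically. With $u=\log\varphi'$, define $\psi=\Xi(\varphi)$ by
$$\psi(x_0)=x_0,\qquad\psi'=e^{\kappa_0u}+a_1\kappa_1+a_2\kappa_2
=e^{\kappa_0u}(1+a_1\kappa_1+a_2\kappa_2).$$
The numbers $a_1,a_2$ are determined by $\psi(x_1)=\varphi(x_1)$ and
$\psi(x_3)=x_3$. Multiplication by $\kappa_0$ is bounded on $H^{1/2}$, so they
depend continuously on $\varphi$, and they vanish for $\varphi=\id$. Hence
$\Xi$ is defined and continuous near $\id$. By construction $\psi=\varphi$ over
$J$ and $\psi=\id$ over $I'$.
\end{pf}

The remaining lemmas use the notation of Section \ref{sec:excl}. For a compact
interval $K$, let $N_K(v)$ be the uniform distance on $K$ between $v$ and the
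affine function that agrees with $v$ at the endpoints. Thus
$b(z)=2N_{K_z}(\phi)/|\phi K_z|$. The next proof is a point selection and
blow-up argument of the kind familiar from regularity theory.

\begin{lemma}\label{select}
Let $[-2r,2r]\subset O$. Suppose that $\phi$ satisfies \eqref{hoelder} and that
$\phi_z\to\id$ locally uniformly whenever $z\to p\in O$. Then there is a
$1$-separated set $Z\subset Q_{2r}$, on which $b>0$, such that:
\begin{enumerate}
\item $\int_{Q_r}b^2\,y^{-2}dx\,dy\le C\,(1+\sum_{z\in Z}b(z)^2)$.
\item The functions $v_z=(\phi_z-\id)/b(z)$, $z\in Z$, form a relatively compact
subset of $C(\R)$. Every limit $v$ along a sequence of distinct points of $Z$ is
non-affine and satisfies $N_{[-T,T]}(v)\le T^{7/4}$ for $T\ge1$.
\end{enumerate}
\end{lemma}

\begin{pf}
Call $z$ {\em dominant} if $b(z)>0$ and $b(w)\le b(z)e^{\frac34d(z,w)}$ for all
$w$. Let $Z$ be a maximal $1$-separated set of dominant points in $Q_{2r}$.

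(1) Let $z\in Q_r$ with $b(z)>0$. Since $b\le2$ is continuous,
$w\mapsto b(w)e^{-\frac34d(z,w)}$ attains its maximum at some $z^*$. Then
$b(z)\le b(z^*)e^{-\frac34d(z,z^*)}$, and $z^*$ is dominant by the triangle
inequality. If $z^*\notin Q_{2r}$, then $e^{-d(z,z^*)}\le y_z/r$ by
\eqref{hyp}, so $b(z)\le Cy_z^{3/4}$. Otherwise some $w\in Z$ lies within
distance $1$ of $z^*$, and $b(z)\le e^{3/2}b(w)e^{-\frac34d(z,w)}$. In either
case
$$b(z)^2\le Cy_z^{3/2}+C\sum_{w\in Z}b(w)^2e^{-\frac32d(z,w)} .$$
Integration gives (1), since a hyperbolic disc of radius $t$ has area $O(e^t)$.

(2) For dominant $z$ and any $w$,
\begin{equation}\label{NK}
N_{K_w}(v_z)=\tfrac12|\phi_zK_w|\,\frac{b(g_zw)}{b(z)}
\le\tfrac12|\phi_zK_w|\,e^{\frac34d(i,w)} .
\end{equation}
Along distinct points of $Z$ we have $y_z\to0$ and hence $\phi_z\to\id$. Fix
$T\ge1$. For $K_w\subset[-T,T]$ we have $e^{d(i,w)}\le C_T/|K_w|$. By
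\eqref{hoelder}, $|\phi_zK_w|\le C_T|K_w|^{7/8}$ for all such $w$, once finitely
many $z$ are discarded. So $N_K(v_z)\le C_T|K|^{1/8}$ for all $K\subset[-T,T]$.
As $v_z(\pm1)=0$, the $v_z$ are uniformly bounded on $[-T,T]$. They lie within
$C_T\epsilon^{1/8}$ of their piecewise affine interpolants on a grid of mesh
$\epsilon$, so they form a totally bounded set. A limit $v$ has
$N_{[-1,1]}(v)=1$, and \eqref{NK} with $w=iT$ gives the growth bound.
\end{pf}

\begin{lemma}\label{test}
Let $v\in C(\R)$ be non-affine with $N_{[-T,T]}(v)=o(T^2)$ as $T\to\infty$, and
let $\Sigma\subset(0,1)$ accumulate at $0$. For every $p\in\R$ there are bounded
intervals $I<J$ of equal length with $p\notin\overline I\cup\overline J$,
$\chi(I,J)\in\Sigma$ and $\beta_v(I,J)<0$.
\end{lemma}

\begin{pf}
Suppose not. For $s<t$ and $\epsilon^2\in\Sigma$, $\epsilon>0$, put
$h=\epsilon(t-s)$, $I=(s,s+h)$ and $J=(t,t+h)$. Then $\chi(I,J)=\epsilon^2$. As
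$\epsilon\to0$,
$$\beta_v(I,J)\to\Theta(s,t):=v'(s)+v'(t)-2v[s,t]$$
in the sense of distributions on $\{s<t\}$. Hence $\Theta\ge0$ off the lines
$s=p$ and $t=p$.

Let $K\ni p$ be a bounded open interval. Integrating in $t$ against a bump
function to the right of $K$ shows that $v'\ge-C$ on $K\setminus\{p\}$. So the
continuous function $v(s)+Cs$ is non-decreasing on $K$, and $v'$ is locally a
signed measure without atoms. Therefore $\Theta$ is locally a measure which
does not charge the two lines, and $\Theta\ge0$ on all of $\{s<t\}$.

By translation invariance, each mollification $u$ of $v$ satisfies
$$0\le u'(s)+u'(t)-2u[s,t]=\tfrac16u'''(s)(t-s)^2+o((t-s)^2)\qquad(t\downarrow s).$$
So $u''$ is non-decreasing. The second differences
$u(\pm3T)-2u(\pm2T)+u(\pm T)$ are $o(T^2)$, which forces $u''(\pm\infty)=0$.
Thus every mollification of $v$ is affine, a contradiction.
\end{pf}

Square-integral characterisations of $\WP$ like the following are known
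\cite{WHS,Bi}. We prove the local form that we need.

\begin{lemma}\label{crit}
Let $\phi$ be an orientation preserving homeomorphism of $\Sone$. Suppose that
for each point there are smooth charts, sending it to $0$, in which $\phi$
satisfies \eqref{hoelder} near $0$, $b(z)\to0$ as $z\to0$, and
$\int_{Q_r}b^2\,y^{-2}dx\,dy<\infty$ for some $r>0$. Then $\phi\in\WP$.
\end{lemma}

\begin{pf}
Write $b_\phi(K_z)$ for $b(z)$. The definition gives
$b_{\psi\phi}(K)\le b_\psi(\phi K)+b_\phi(K)$, and $b_\psi(K)=O(|K|)$ for a
smooth diffeomorphism $\psi$. The periodic lift $\varphi$ of the homeomorphism
is locally of the form $\psi_1\phi\psi_2$ with smooth $\psi_1,\psi_2$. By
\eqref{hoelder},
$$b_\varphi(K)\le b_\phi(\psi_2K)+C|K|^{7/8}.$$
In terms of the endpoints $s<t$ of $K_z$, the measure $y^{-2}dx\,dy$ is
$2(t-s)^{-2}ds\,dt$, and $\psi_2$ changes it by a bounded factor. By
compactness, $b_\varphi\to0$ uniformly as $y\to0$, and $b_\varphi^2y^{-2}$ is
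integrable over $[0,2\pi]\times(0,\infty)$.

In particular $\varphi$ is quasisymmetric. Its Beurling--Ahlfors extension
$$F(x+iy)=\frac1{2y}\int_{x-y}^{x+y}\varphi
+\frac iy\Big(\int_x^{x+y}\varphi-\int_{x-y}^x\varphi\Big)$$
is thus a quasiconformal homeomorphism of the upper half-plane \cite{BA}. This
extension commutes with increasing affine maps and sends $\id$ to the identity.
Its first derivatives at $i$ are bounded linear functionals of
$\varphi\in C[-1,1]$. Hence its Beltrami coefficient satisfies
$|\bar\partial F/\partial F|(z)\le Cb_\varphi(K_z)$.

Through $z\mapsto e^{iz}$, $F$ descends to a quasiconformal map of the punctured
disc, and so of the disc, with the given boundary values. The hyperbolic area of
the disc pulls back to $(\sinh y)^{-2}dx\,dy\le y^{-2}dx\,dy$. So the Beltrami
coefficient is square integrable for the hyperbolic metric. By Shen's theorem
\cite[Theorem 1.1]{Sh18}, a circle homeomorphism has such an extension exactly
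when it is absolutely continuous with $\log\varphi'\in H^{1/2}$.
\end{pf}

\end{document}
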